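# Balanced summation and trans-series for analytic nonlinear systems of ODEs of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a summation operator along the positive real axis for the formal power series solutions of all analytic systems of ordinary differential equations. There is no restriction on the rank, on resonances or on the linear part. The sum depends on the series alone, is real for real series, and commutes with differentiation, analytic substitution and composition.

If the decaying exponentials of a system have a common order, in particular if its leading matrix is invertible, the summed trans-series converge. They give all solutions with the prescribed asymptotic series, and the Stokes transition is polynomial. With two different orders, the summed trans-series can diverge everywhere.

As an application, all real formal solutions are realized in a single o-minimal structure.

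## 1. Introduction and main results

We study, near $x=\infty$, the equation

$$y'=F(x,y),\qquad F\in\mathcal M_n^n,\qquad \mathcal M_n:=\mathbb C\{x^{-1},y_1,\dots,y_n\}[x], \tag{1.1}$$

together with a formal solution $\tilde y_0\in x^{-1}\mathbb C[[x^{-1}]]^n$. We call such a pair a *system*. The linearized equation $w'=\partial_yF(x,\tilde y_0)w$ has a formal fundamental matrix

$$\tilde\Phi=\tilde H(x)\,x^{-B}e^{-Q(x)},\qquad Q=\operatorname{diag}(q_1,\dots,q_n), \tag{1.2}$$

where $B$ is a Jordan matrix commuting with $Q$. The $q_j$ are the *exponents* of the system. After a substitution $x\mapsto x^\nu$ we have $q_j\in x\mathbb C[x]$ and $\tilde H\in GL_n(\mathbb C((x^{-1})))$, and the system is then called *unramified*.

An exponent is *decaying* if its leading coefficient has positive real part. With one constant $C_j$ for each decaying exponent, (1.1) has the trans-series solution

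$$\tilde y(C)=\sum_{a\ge0}C^a\,\tilde y_a,\qquad \tilde y_a\in e^{-a\cdot q}\,x^{-a\cdot\beta}\,\mathbb C((x^{-1}))[\log x]^n, \tag{1.3}$$

where $a$ is a multi-index and $\beta_j=B_{jj}$ (see §2.3).

Costin [C1] summed (1.3) along a Stokes line by a balanced average of analytic continuations, and showed that the sums exhaust the solutions asymptotic to $\tilde y_0$. He assumed rank one, an invertible leading matrix whose eigenvalues have distinct arguments, a condition on $B$, and a single constant $C$. In [C2] he allowed several constants and removed the condition on $B$, still in rank one and under nonresonance conditions. Braaksma and Kuik [BK] obtained related results for differential and difference equations.

For arbitrary systems, $\tilde y_0$ is multisummable [Br, RS2]. However, if $\mathbb R^+$ is a singular direction, the two lateral sums of a real series need not be real. Écalle's accelero-summation with well-behaved averages [E, EM] is designed to produce real sums in great generality, but I know of no proof that it applies to every system (1.1); compare the discussions in [ADH, LS].

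Without summation, Le Gal and Sanz [LS] proved that a real formal solution is the expansion of some non-oscillating real solution. Van der Hoeven [H] embedded differentially algebraic trans-series in a Hardy field. Both constructions involve choices.

Let $\mathcal D_1$ be the set of all series $h(x,\tilde y_0)$, where $h\in\mathcal M_n$ and $\tilde y_0$ is the formal solution of any unramified system, in any dimension. Let $\mathcal D$ be the set of Puiseux series $\tilde f$ such that $\tilde f(x^\nu)\in\mathcal D_1$ for some $\nu$. Then $\mathcal D$ is a differential field containing the components of the formal solution of every system. It also contains all the power series occurring in (1.3).

**Theorem 1.** *For each $t\in\mathbb C$ there is an operator $\mathcal S_t$, constructed without arbitrary choices, which assigns to each $\tilde f\in\mathcal D$ a function analytic for large $x$ in a sector around $\mathbb R^+$. It has the following properties.*

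*i) $\mathcal S_t\tilde f\sim\tilde f$. The operator $\mathcal S_t$ is an embedding of differential fields, and*

$$\mathcal S_t\,g(x,\tilde f_1,\dots,\tilde f_m)=g(x,\mathcal S_t\tilde f_1,\dots,\mathcal S_t\tilde f_m) \tag{1.4}$$

*for $g\in\mathcal M_m$ and $\tilde f_i=o(1)$. In particular $\mathcal S_t\tilde y_0$ solves (1.1).*

*ii) If $\tilde f,\tilde g\in\mathcal D$ and $\tilde g$ has leading term $\alpha x^\mu$ with $\alpha,\mu>0$, then $\tilde f\circ\tilde g\in\mathcal D$ and*

$$\mathcal S_t(\tilde f\circ\tilde g)=(\mathcal S_t\tilde f)\circ(\mathcal S_t\tilde g).$$

*iii) $\mathcal S_0$ and $\mathcal S_1$ are the two lateral multisums. The* balanced sum *$\mathcal S_{1/2}$ commutes with complex conjugation, so it sends real series to real functions.*

We apply $\mathcal S_t$ to $\tilde y_a$ by summing its power series and leaving exponentials, powers and logarithms unchanged.

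**Theorem 2.** *Consider an unramified system whose decaying exponents all have the same degree $k$, and let $t\in\mathbb C$.*

*i) There is $\delta>0$ such that, for $C$ in any bounded set, the series*

$$y^t(x;C)=\sum_{a\ge 0}C^a\,(\mathcal S_t\tilde y_a)(x) \tag{1.5}$$

*converges uniformly for $|\arg x|<\delta$ and $|x|$ large. Its sum is a solution of (1.1) asymptotic to $\tilde y_0$.*

*ii) Every solution asymptotic to $\tilde y_0$ in a sector around $\mathbb R^+$ equals $y^t(x;C)$ for exactly one $C$.*

*iii) The relation $y^t(x;C)=y^0(x;\Psi_t(C))$ defines a polynomial automorphism $\Psi_t$. If all exponents have the form $q_j=\lambda_jx^k$, with $\lambda_j=0$ allowed, then $\Psi_{s+t}=\Psi_s\circ\Psi_t$ and*

$$\Psi_t(C)_j=C_j+\sum_{a:\ \lambda_j-a\cdot\lambda\,\in\,(0,\infty)}S_{j,a}(t)\,C^a, \tag{1.6}$$

*where the $S_{j,a}$ are polynomials in $t$.*

After a ramification, the hypothesis holds for every equation $y'=x^{k-1}f(x^{-1},y)$ with $f$ analytic and $\partial_yf(0,0)$ invertible. Any rank, any Jordan blocks and any resonances are allowed. Formula (1.6) applies to every rank one system with a diagonalizable leading matrix, even a singular one. In that case it is enough in ii) to have the asymptotic behavior along $\mathbb R^+$ (Appendix A.2).

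In the setting of [C1], (1.6) reduces to $\Psi_t(C)=C+tS$. Thus $y^{1/2}$ is Costin's balanced sum, and we recover his Theorem 2. Under resonance, the balanced sum is no longer obtained by halving the jump of $C$. For $\lambda=(1,2)$ we have $\Psi_1(C)=(C_1+S_1,\ C_2+S_2C_1+S_3)$, and (1.6) with the group law gives

$$\Psi_{1/2}(C)=\Big(C_1+\tfrac12S_1,\ C_2+\tfrac12S_2C_1+\tfrac12S_3-\tfrac18S_1S_2\Big).$$

The hypothesis of Theorem 2 cannot simply be dropped.

**Proposition 3.** *Let $\pi/4<\arg\lambda<\pi/2$, and consider*

$$y_1'=-\lambda y_1,\qquad y_2'=-2xy_2+\frac{y_1^2}{1-y_1},\qquad \tilde y_0=0. \tag{1.7}$$

*For $t=1/2$, the series (1.5) diverges for every $x$ and every $C$ with $C_1\ne0$.*

We do not give a convergence criterion for systems with several decaying degrees. Nor do we describe the singularities in the Borel plane, as [C1, C2] do in the nonresonant case.

Finally, let $\mathbb R_{\rm an}$ be the real field with the restricted analytic functions.

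**Corollary 4.** *Expand $\mathbb R_{\rm an}$ by the balanced sums of all real formal solutions of all real systems (1.1), each restricted to a closed half-line on which it is analytic. The resulting structure is o-minimal.*

O-minimality was known for series multisummable in the direction $\mathbb R^+$ [DS], and for individual solutions under additional hypotheses on the system [RSS, LSS]. For systems (1.1), Corollary 4 strengthens the non-oscillation theorem of [LS].

## 2. Proofs and further results

### 2.1. Outline of the proofs of the main results

We sum all of $\mathcal D_1$ at once, one exponential order at a time. At stage $k$ the sum is known up to errors $O(e^{-c|x|^k})$. A convolution equation gives two lateral improvements of it. They differ by a Stokes automorphism $\mathfrak S$, and we correct one of them by $\mathfrak S^t$.

The correction is performed only modulo $O(e^{-N|x|^k})$, for every $N$. For this reason we need neither growth estimates in the Borel plane nor convergence of trans-series. The differential equation then turns the corrected object into true solutions, determined up to errors of order $k+1$.

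Several ingredients are borrowed. Taking half of the Stokes automorphism is Écalle's median summation [E]; see also [DP]. The separation of the Stokes phenomenon by levels is in [MaR] for linear equations. Solutions modulo exponentially small functions come from [MR, RS2]. The treatment of the convolution equation adapts [Br] and [C1], and the shift argument at the end of §2.7 is from [RSS].

*Key to the proofs.* The inductive step consists of Propositions 9, 11 and 12. Theorem 1 is proved in §2.7, Theorem 2 in §2.8, Corollary 4 in §2.9 and Proposition 3 in Appendix A.1.

### 2.2. Notation and classical results

A *germ at $\theta\in\mathbb R$* is a function holomorphic for large $x$ in a sector around $\arg x=\theta$. Germs form a sheaf $\mathcal O$ on $\mathbb R$. The subsheaf $\mathcal A$ consists of the germs with an asymptotic expansion in $\mathbb C((x^{-1}))$. The subsheaf $\mathcal E^\kappa$ consists of those that are $O(e^{-c|x|^\kappa})$ for some $c>0$. Put $J_0=\mathbb R$ and $J_k=(-\frac\pi{2k},\frac\pi{2k})$.

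When an integer $k\ge1$ is fixed, we write

$$v_\theta(f)=\sup\{c\in\mathbb R:\ f=O(e^{-c|x|^k})\text{ in some sector around }\theta\}.$$

This is lower semicontinuous in $\theta$. It does not decrease under differentiation, or under multiplication by a function of polynomial growth.

We denote by $\lambda_j$ the coefficient of $x^k$ in $q_j$. If $\deg q_j\le k$, then $v_\theta(e^{-q_j})=\Re(\lambda_je^{ik\theta})$. If $\deg q_j>k$, then either $e^{-q_j}\in\mathcal E^{\deg q_j}$ at $\theta$, or $v_\theta(e^{-q_j})=-\infty$. The *residual* of $u$ is $u'-F(x,u)$.

We use four known facts.

**(F1)** (Hukuhara–Turrittin; [W, §19], [PS, Ch. 3 and 7].) A linear system $w'=\tilde Aw$ over $\mathbb C((x^{-1}))$ has a formal fundamental matrix (1.2), possibly ramified. Ramification is needed only if some $q_j$ is not a polynomial in $x$. The exponents of a block triangular system are those of its diagonal blocks. If $A\sim\tilde A$ at $\theta$, then $w'=Aw$ has near $\theta$ a fundamental matrix $\Phi=Hx^{-B}e^{-Q}$ with $H\sim\tilde H$.

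Since $(Hx^{-B})^{\pm1}$ grow at most polynomially, any matrix $\Phi$ of this form satisfies

$$v_\theta(\Phi b)=\min_{b_j\ne0}v_\theta(e^{-q_j})\qquad(b\in\mathbb C^n). \tag{2.1}$$

**(F2)** ([RS1, RS2].) The formal solution of an unramified system is Gevrey of order one: its coefficients are $O(K^mm!)$.

**(F3)** (Ramis–Sibuya; see [MR].) Asymptotic expansion is a bijection from the sections of $\mathcal A/\mathcal E^1$ over the circle of directions onto the Laurent series of Gevrey order one.

**(F4)** (Relative Watson lemma [MR].) If $1\le\kappa<\kappa'$, every section of $\mathcal E^\kappa/\mathcal E^{\kappa'}$ over an open interval of length greater than $\pi/\kappa$ is zero.

The difference of two solutions asymptotic to $\tilde y_0$ satisfies a linear equation $w'=Aw$ with $A\sim\partial_yF(x,\tilde y_0)$. Hence (F1) and (2.1) apply to it.

### 2.3. The formal solutions

Finitely many systems can be juxtaposed to form a single one. We may also substitute $y=P(x)+x^{-M}u$, where $P$ is the truncation of $\tilde y_0$ at order $x^{-M}$. This preserves the exponents. For large $M$, it turns a given $h\in\mathcal M_n$ with $h(x,\tilde y_0)=o(1)$ into a convergent series in $(x^{-1},u)$ vanishing at the origin. It follows that $\mathcal D_1$ is closed under the substitutions (1.4), and that it is a differential field.

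Now substitute $y=P+Gu$ in an unramified system. Here $G$ is a long truncation of $\tilde H$ times a large negative power of $x$, and $P$ is a still longer truncation of $\tilde y_0$. We obtain the *prepared form*

$$y'=-Q'y+x^{-1}g(x^{-1},y),\qquad g\text{ analytic at }(0,0),\qquad\tilde y_0=O(x^{-M}), \tag{2.2}$$

with $M$ as large as we wish. The substitution does not change $v_\theta$ of differences or of residuals.

Suppose that a vector $\tilde u$ of Laurent series solves $u'=\tilde Au+\tilde r$, with coefficients in $\mathcal D_1$ and $\tilde A$ unramified. Then its entries lie in $\mathcal D_1$. Indeed, append $x^{-M}u$ to the system that defines the coefficients; the new linearization is block triangular. In particular $\tilde H\in GL_n(\mathcal D_1)$, since

$$\tilde H'=\partial_yF(x,\tilde y_0)\tilde H+\tilde H(Q'+B/x) \tag{2.3}$$

is a linear system with exponents $q_i-q_j$.

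Let $\mathcal U$ be the differential algebra that has, as a basis over $\mathcal D_1$, the monomials

$$e^{-q}x^\beta(\log x)^m,\qquad q\in x\mathbb C[x],\quad 0\le\Re\beta<1,\quad m\ge0.$$

Every element of $\mathcal U$ has a primitive in $\mathcal U$. To see this, note that $u'+(\beta/x-q')u=\tilde f$ has a Laurent solution, which lies in $\mathcal D_1$. The only exception is $q=0$, $\beta=0$, where a term in $1/x$ must first be removed and integrated to a logarithm. Now use induction on $m$. We write $\int$ for the primitive with zero constant term.

Substituting (1.3) into (1.1) gives the hierarchy

$$\tilde y_a'=\partial_yF(x,\tilde y_0)\tilde y_a+R_a\qquad(|a|\ge1). \tag{2.4}$$

Here $R_a$ is a polynomial in the earlier $\tilde y_{a'}$ and the derivatives $\partial_y^lF(x,\tilde y_0)$, and $R_a=0$ if $|a|=1$. We define $\tilde y_{e_j}$ to be the $j$-th column of $\tilde\Phi$, and

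$$\tilde y_a=\tilde\Phi\textstyle\int\tilde\Phi^{-1}R_a\qquad(|a|\ge2).$$

These elements of $\mathcal U^n$ have the form (1.3). Their power series come from systems whose exponents are integer combinations of the $q_j$. Moreover,

$$C\text{ is the constant term of }\tilde\Phi^{-1}(\tilde y(C)-\tilde y_0). \tag{2.5}$$

**Lemma 5.** *Let $T\in\mathcal U$ be nonzero and contain only exponentials $e^{-q}$ with $\deg q\le k$. Replace each of its power series by a germ at $0$ asymptotic to it, and call the result $f$. Then $v_0(f)$ is the least of the numbers $v_0(e^{-q})$.*

*Proof.* One inequality is clear. For the other, choose a small $\theta$ at which no difference of two distinct $q$'s has a purely imaginary leading term. On this ray one $e^{-q}$ exceeds all the others by an exponential factor. Its coefficient has the form

$$|x|^{\gamma}(\log|x|)^m\Big(\sum_lc_l|x|^{i\tau_l}+o(1)\Big),$$

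with distinct real $\tau_l$ and nonzero $c_l$. A nonzero trigonometric polynomial does not tend to zero. So $|f|\ge|x|^{\gamma-1}|e^{-q}|$ along a sequence of points tending to infinity on the ray. Let $\theta\to0$. ∎

### 2.4. Estimates near a fixed direction

**Lemma 6.** *Let $r$ be a germ at $\theta$ with $v_\theta(r)>c>0$. Let $g(x,w)$ be holomorphic for $x$ in a sector around $\theta$ and for small $w$, with $g(x,0)=0$ and $\partial_wg=O(1/x)$. Then*

$$w'+Q'w=r+g(x,w)$$

*has a solution with $v_\theta(w)>c$. If $r$ and $g$ depend holomorphically on a parameter, with uniform bounds, then so does $w$, on a fixed domain. Also, $w=0$ when $r=0$.*

*Proof.* After a rotation, $\theta=0$. Choose $c'\in(c,v_0(r))$ such that none of the polynomials $q_j-c'x^k$ is zero. For small $\delta$, and then large $s_0$, let

$$\Omega=\{e^{s+i\vartheta}:\ s\ge s_0,\ |\vartheta|\le\delta\min(1,s-s_0)\}.$$

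Let $P=q_j-c'x^k$ have leading term $\mu x^d$. Each $x\in\Omega$ is the end point of a path $\gamma_x\subset\Omega$ along which $\Re P$ increases at a rate at least $\kappa$ per unit length, with $\kappa>0$ independent of $s_0$:

- If $\Re\mu>0$, take the straight segment, in the coordinates $(s,\vartheta)$, from the vertex of $\Omega$.
- If $\Re\mu<0$, come from infinity along the radius.
- If $\Re\mu=0$, come from infinity along the side of $\Omega$ on which $\Re P\to-\infty$, and then follow the arc $|\zeta|=|x|$.

In the last case the bound follows by differentiating the leading part $\pm|\mu|e^{ds}\sin d\vartheta$ of $\Re P$. Hence

$$U\mapsto\int_{\gamma_x}e^{P(\zeta)-P(x)}U(\zeta)\,d\zeta$$

is a right inverse of $d/dx+P'$ on bounded holomorphic functions, of norm at most $1/\kappa$. So $d/dx+Q'$ has a right inverse $\mathcal K$ that is bounded, uniformly in $s_0$, for the norm $\sup_\Omega|e^{c'x^k}w|$.

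As $s_0\to\infty$, the norm of $r$ and the Lipschitz constant of $g$ tend to zero. Thus $w\mapsto\mathcal K(r+g(x,w))$ is a contraction of the unit ball. Its fixed point has the stated properties. ∎

In the next two lemmas the system is unramified.

**Lemma 7.** *Put $c_0=\max|\lambda_j|$. Let $u\sim\tilde y_0$ be a germ at $\theta$ whose residual $r$ satisfies $v_\theta(r)>c_0$. Then there is a solution $y$ with $v_\theta(y-u)>c_0$. It is unique modulo $\mathcal E^{k+1}$, and $v_\theta(y-u)\ge v_\theta(r)$.*

*Proof.* Use the form (2.2). For each $c\in[c_0,v_\theta(r))$, Lemma 6 applied to $y-u$ gives a solution with $v_\theta(y-u)>c$. The difference of two such solutions has $v_\theta>c_0$. By (2.1) it involves only exponents of degree at least $k+1$ whose exponentials decay at $\theta$. So it lies in $\mathcal E^{k+1}$. ∎

The condition $v_\theta(y-u)>c_0$ is open in $\theta$. Therefore the solutions obtained in neighboring directions agree modulo $\mathcal E^{k+1}$.

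**Lemma 8.** *Let $y_0\sim\tilde y_0$ and $H\sim\tilde H$ be germs at $\theta$ that satisfy (2.3) modulo $\mathcal E^{k+1}$, and put $\Phi=Hx^{-B}e^{-Q}$. Let $c,\rho>0$. Let $u_1,u_2$ have residuals with $v_\theta\ge c+\rho$, and assume*

$$v_\theta(u_i-y_0)\ge\rho,\qquad v_\theta(u_1-u_2)\ge c.$$

*Then $v_\theta(u_1-u_2-\Phi b)>c+\rho/2$ for some $b\in\mathbb C^n$.*

*Proof.* Put $w=u_1-u_2$. By Taylor's formula, $v_\theta(w'-\partial_yF(x,y_0)w)\ge c+\rho$. So $W=H^{-1}w$ satisfies $W'+(Q'+B/x)W=r$ with $v_\theta(r)\ge c+\rho$. By Lemma 6 this equation has a solution with $v_\theta>c+\rho/2$. That solution differs from $W$ by $x^{-B}e^{-Q}b$ for some $b$. ∎

### 2.5. The convolution equation away from the Stokes ray

A *morphism* is a map from $\mathcal D_1$ to sections of some $\mathcal A/\mathcal E^k$ that preserves asymptotic expansions and commutes with $d/dx$ and with the substitutions (1.4). In particular it is a ring homomorphism. We shall construct morphisms

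$$\sigma_k:\mathcal D_1\to\Gamma(J_{k-1},\mathcal A/\mathcal E^k),\qquad k=1,2,\dots,$$

such that $\sigma_{k+1}$ reduces to $\sigma_k$ modulo $\mathcal E^k$.

By (F2) and (F3), each $\tilde f\in\mathcal D_1$ is the expansion of a unique section $\sigma_1\tilde f$ over the circle. Uniqueness makes $\sigma_1$ a morphism. In this subsection and the next, $k$ is fixed and $\sigma_k$ is given.

**Proposition 9.** *For $\tilde f\in\mathcal D_1$ and small $\epsilon>0$, the section $\sigma_k\tilde f$ has unique lifts to $\mathcal A/\mathcal E^{k+1}$,*

$$\sigma^+\tilde f\ \text{ over }\ \big(-\tfrac\pi{2k}-\epsilon,\tfrac\pi{2k}\big),\qquad\sigma^-\tilde f\ \text{ over }\ \big(-\tfrac\pi{2k},\tfrac\pi{2k}+\epsilon\big).$$

*The maps $\sigma^\pm$ are morphisms. For every unramified system, $\sigma^\pm\tilde y_0$ are locally represented by solutions, and there is $\rho>0$ with*

$$v_\theta(\sigma^+\tilde y_0-\sigma^-\tilde y_0)\ge\rho\cos k\theta\qquad(\theta\in J_k). \tag{2.6}$$

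*Proof.* Uniqueness is (F4), and it implies that $\sigma^\pm$ are morphisms. For existence it suffices to lift $\sigma_k\tilde y_0$ for a system (2.2) with $M=2k$. Put $z=x^k$.

*Step 1: the Borel transform.* The interval $J_{k-1}$ contains the closure of $J_k$. So $\sigma_k\tilde y_0$ is represented on a sector $|\arg z|\le\pi/2+\eta$ by finitely many functions $u_i=O(z^{-2})$ on consecutive overlapping sectors. Their differences $d_i=u_{i+1}-u_i$ are $O(e^{-c|z|})$.

Take a half-line $\ell_i$ in each overlap, and form the Cauchy–Heine integral

$$\chi_i(z)=\frac1{2\pi i}\int_{\ell_i}\frac{d_i(\zeta)}{\zeta-z}\,d\zeta .$$

It has the jump $d_i$ across $\ell_i$, and an expansion in $1/z$ of Gevrey order one. Modulo $\mathcal E^k$, it is therefore a truncated Laplace transform of a function holomorphic at $p=0$.

The functions $u_i-\sum_l\chi_l$ fit together into one holomorphic function of the form $\text{const}/z+O(z^{-2})$. This is the Laplace transform of a function holomorphic in $|\arg p|<\eta$ and bounded near $0$.

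After decreasing $\eta$, we obtain a bounded holomorphic function $Y$ on $\Delta=\{0<|p|<2\rho,\ |\arg p|<\eta\}$ such that, for $|\varphi|<\eta$,

$$\sigma_k\tilde y_0=\int_0^{\rho e^{i\varphi}}Y(p)e^{-pz}\,dp\pmod{\mathcal E^k}\qquad\text{where }|k\theta+\varphi|<\tfrac\pi2. \tag{2.7}$$

We take $\eta$ so small that no nonzero $\lambda_j$ satisfies $0<|\arg\lambda_j|<\eta$.

*Step 2: the equation for $Y$.* Divide the $j$-th equation of (2.2) by $kx^{k-1}$ if $\deg q_j\le k$, and by $q_j'$ otherwise. It becomes, respectively,

$$\partial_zy_j+\lambda_jy_j=x^{-1}G_j(x^{-1},y)\qquad\text{or}\qquad y_j=x^{-1}\big(A_j(x^{-1})\partial_zy_j+G_j(x^{-1},y)\big),$$

with $A_j,G_j$ analytic. Replace each $x^{-m}$ by its Borel transform $p^{m/k-1}/\Gamma(m/k)$. We obtain

$$D(p)Y=\mathcal N(Y):=-\hat A*(pY)+\sum_{l}\hat G_l*Y^{*l}. \tag{2.8}$$

Here $D(p)$ is diagonal, with entries $\lambda_j-p$ in the first case and $1$ in the second.

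On a ray from the origin use the norm $\|Y\|_b=\int e^{-b|p|}|Y||dp|$. It is submultiplicative for convolution, and $\|Y\|_b\to0$ as $b\to\infty$. Every coefficient contains the factor $x^{-1}$, and the Borel transform of $x^{-m}$ has norm $b^{-m/k}$. Hence, for some $\mu$,

$$\|\hat A\|_b\le\varepsilon(b),\qquad\|\hat G_l\|_b\le\varepsilon(b)\mu^{|l|},\qquad\varepsilon(b)\to0\ \text{ as }b\to\infty. \tag{2.9}$$

Take an integrable function on a segment $[0,Te^{i\varphi}]$ and extend it by zero along the ray. By (2.9), the residual of its Laplace transform, in the rearranged system, is the Laplace transform of $DY-\mathcal N(Y)$.

For the integral (2.7) this residual is exponentially small, because $\sigma_k$ is a morphism. A function whose Laplace transform is $O(e^{-c|z|})$ on the conjugate ray vanishes almost everywhere for $|p|<c$. So (2.8) holds near $0$ on each ray, and by analyticity it holds in $\Delta$.

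*Step 3: continuation.* Fix $T>0$ and $\tau$ with $0<|\arg\tau|<\eta$. We seek $Y(\tau s)$ for $0\le s\le T$. For $s\le s_0$, where $s_0|\tau|<\rho$, we keep the known values. For $s>s_0$ we require $Y=D^{-1}\mathcal N(Y)$.

The matrix $D(\tau s)^{-1}$ is bounded on $[s_0,T]$. By (2.9), for large $b$ this is a fixed point problem for a contraction of the ball $\|Y\|_b\le1/(4\mu)$. Any two integrable solutions lie in this ball when $b$ is large, so the solution is unique. Hence it depends only on $p=\tau s$.

The contraction is holomorphic in $\tau$ and locally uniform. So

$$\int_0^{\tau T}Y\,dp=\tau\int_0^TY(\tau s)\,ds$$

is holomorphic in $\tau$. Thus $Y$ continues holomorphically, as a solution of (2.8), to the two sectors $0<\pm\arg p<\eta$.

*Step 4: the lifts.* Given $\theta$ with $-\pi/2-\eta<k\theta<\pi/2$, choose $\varphi\in(0,\eta)$ with $|k\theta+\varphi|<\pi/2$. Put

$$u_{T,\varphi}=\int_0^{Te^{i\varphi}}Y(p)e^{-pz}\,dp .$$

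By Step 2, its residual has $v_\theta\ge T\cos(k\theta+\varphi)$. By Cauchy's theorem,

$$v_\theta(u_{T,\varphi}-u_{T',\varphi'})\ge\min\big(T\cos(k\theta+\varphi),\ T'\cos(k\theta+\varphi')\big).$$

For large $T$, Lemma 7 therefore gives local solutions whose classes modulo $\mathcal E^{k+1}$ do not depend on $T$ or $\varphi$. They define $\sigma^+\tilde y_0$, which lifts $\sigma_k\tilde y_0$ by (2.7). Negative $\varphi$ give $\sigma^-\tilde y_0$.

On $J_k$, Cauchy's theorem also shows that each lift differs from $\int_0^\rho Ye^{-pz}dp$ by a germ with $v_\theta\ge\rho\cos k\theta$. This proves (2.6). ∎

### 2.6. The Stokes automorphism and its powers

Let $\mathcal R$ be the ring of sections $f$ of $\mathcal O/\mathcal E^{k+1}$ over $J_k$ for which

$$v(f):=\inf_{\theta\in J_k}\frac{v_\theta(f)}{\cos k\theta}\ge0 .$$

Let $\hat{\mathcal R}=\varprojlim_N\mathcal R/\{v\ge N\}$.

A section of $\mathcal A/\mathcal E^{k+1}$ over $J_k$ is *of differential type* if it equals $h(x,y)$, where $h\in\mathcal M_n$ and the section $y$ is locally represented by solutions of an unramified system, asymptotic to its formal solution. As in §2.3, these sections are closed under differentiation and the substitutions (1.4). The sections $\sigma^\pm\tilde f$ are of differential type.

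**Lemma 10.** *A section of differential type is determined by its image in $\hat{\mathcal R}$.*

*Proof.* Let $w=h(x,y)$ have image zero. Put $\mathsf D=\partial_x+F\cdot\partial_y$. The ring $\mathcal M_n$ is Noetherian, so $\mathsf D^mh=\sum_{i<m}h_i\mathsf D^ih$ for some $m$ and some $h_i\in\mathcal M_n$. Each local representative of $w$ thus satisfies

$$w^{(m)}=\sum_{i<m}h_i(x,y(x))\,w^{(i)}. \tag{2.10}$$

The exponents of (2.10) may be ramified, but they are determined by the series $h_i(x,\tilde y_0)$. Choose $\kappa\in(k,k+1)$ below all of their degrees that exceed $k$.

Since $v_\theta(w)=\infty$, (2.1) shows that $w\in\mathcal E^\kappa$ at each $\theta\in J_k$. The length of $J_k$ exceeds $\pi/\kappa$, so $w=0$ by (F4). ∎

Let $\mathcal T\subset\mathcal U$ be spanned over $\mathcal D_1$ by the monomials with $q=\omega x^k+(\text{lower degrees})$ and $\omega\ge0$. We call $\omega$ the *weight*, and write $v(T)$ for the least weight in $T$. The completion $\hat{\mathcal T}$ consists of the series with finitely many monomials below each weight.

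Extend $\sigma^\pm$ to $\mathcal T$ by fixing the monomials. By Lemma 5, $v(\sigma^\pm T)=v(T)$. We thus obtain two embeddings of differential algebras

$$\sigma^\pm:\hat{\mathcal T}\to\hat{\mathcal R},$$

with closed images.

The substitutions (1.4) extend to arguments in $\hat{\mathcal T}$ of the form $\tilde f+T$, with $\tilde f=o(1)$ in $\mathcal D_1$ and $v(T)>0$, by Taylor expansion at $\tilde f$. In $\hat{\mathcal R}$ they are defined by continuity from $\mathcal R$. By Taylor's formula, $\sigma^\pm$ commute with them.

**Proposition 11.** *Consider an unramified system. Call $C$* admissible *if $C_j\ne0$ only when $\deg q_j=k$ and $\lambda_j>0$. For each admissible $C$ there is an admissible $C'$ with*

$$\sigma^-\tilde y(C)=\sigma^+\tilde y(C').$$

*Proof.* Take $\rho$ as in (2.6), and no larger than any positive $\lambda_j$. Put $w=\sigma^-\tilde y(C)-\sigma^+\tilde y(C')$. For $C'=0$ we have $v(w)\ge\rho$. We show that if $v(w)\ge c\ge\rho$, then a change of $C'$ achieves $v(w)\ge c':=c+\rho/2$.

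Both terms of $w$ solve (1.1) in $\hat{\mathcal R}$. Replace them by truncations at a high weight, which lie in $\mathcal R^n$. At each $\theta\in J_k$ apply Lemma 8, with $y_0=\sigma^+\tilde y_0$, $H=\sigma^+\tilde H$, and the rates $c\cos k\theta$ and $\rho\cos k\theta$. We get $b(\theta)$ with

$$v_\theta(w-\Phi b(\theta))>c'\cos k\theta .$$

This inequality persists, with the same vector, in nearby directions. Put

$$I_j=\{\theta\in J_k:\ v_\theta(e^{-q_j})\le c'\cos k\theta\}.$$

By (2.1), $b_j(\theta)$ is locally constant on $I_j$. Since $v(w)\ge c$, it vanishes wherever $v_\theta(e^{-q_j})<c\cos k\theta$. There are three cases.

- Suppose $\deg q_j>k$. Then $v_\theta(e^{-q_j})=-\infty$ on $I_j$, so $b_j=0$ there.
- Suppose $\deg q_j\le k$ and $\lambda_j$ is not real. Then $v_\theta(e^{-q_j})/\cos k\theta=\Re\lambda_j-\Im\lambda_j\tan k\theta$ is monotone and takes all real values. So $I_j$ is an interval containing points where this ratio is less than $c$, and again $b_j=0$ on $I_j$.
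- Suppose $\deg q_j\le k$ and $\lambda_j$ is real. Then $I_j$ is empty or equal to $J_k$. In the latter case $b_j$ is constant, and it is zero unless $c\le\lambda_j\le c'$.

The values of $b_j$ outside $I_j$ do not affect the inequality. So one admissible vector $b$, supported where $c\le\lambda_j\le c'$, serves for all $\theta$.

Every term of $\tilde y(C'+b)-\tilde y(C')-\tilde\Phi b$ has $|a|\ge2$ and involves an index $j$ with $b_j\ne0$. Its weight is therefore at least $c+\rho$. Replacing $C'$ by $C'+b$ gives $v(w)\ge c'$.

Once $c>\max|\lambda_j|$, all further corrections are zero. Then $v(w)=\infty$. ∎

Taking $C=0$, we see that $\sigma^-\mathcal D_1\subset\sigma^+\hat{\mathcal T}$, and hence $\sigma^-\hat{\mathcal T}\subset\sigma^+\hat{\mathcal T}$. The opposite inclusion holds by symmetry. Therefore

$$\mathfrak S:=(\sigma^+)^{-1}\sigma^-$$

is an automorphism of $\hat{\mathcal T}$. It fixes the monomials, preserves $v$, and commutes with $d/dx$ and with substitutions. For $\tilde f=h(x,\tilde y_0)$ and $m\in\mathbb N$, Proposition 11 gives

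$$\mathfrak S^m\tilde f=h(x,\tilde y(C^{(m)})),\qquad C^{(m)}\text{ admissible}. \tag{2.11}$$

The case $m=1$ shows that $\mathfrak S-1$ strictly increases $v$ on nonzero elements. All weights in (2.11) lie in the discrete semigroup generated by the positive $\lambda_j$. Hence $v((\mathfrak S-1)^m\tilde f)\to\infty$. By linearity over the monomials and density, the same holds for every element of $\hat{\mathcal T}$. We may therefore define

$$\mathfrak S^t=\sum_{m\ge0}\binom tm(\mathfrak S-1)^m\qquad(t\in\mathbb C).$$

Below any given weight, $\mathfrak S^tT$ is a polynomial in $t$. So identities that hold for $t\in\mathbb N$ extend to all $t$. Thus $\mathfrak S^t$ commutes with $d/dx$ and with substitutions, $\mathfrak S^{s+t}=\mathfrak S^s\mathfrak S^t$, and $(\mathfrak S^{-1})^t=\mathfrak S^{-t}$.

**Proposition 12.** *For each $\tilde f\in\mathcal D_1$ there is a unique section $\sigma_{k+1}\tilde f$ of differential type whose image in $\hat{\mathcal R}$ is $\sigma^+\mathfrak S^t\tilde f$. The map $\sigma_{k+1}$ is a morphism and reduces to $\sigma_k$. Each $\sigma_{k+1}\tilde y_0$ is locally represented by solutions.*

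*Proof.* The element $\sigma^+\mathfrak S^t\tilde y_0$ solves (1.1) in $\hat{\mathcal R}$. Let $u_N\in\mathcal R^n$ be its part of weight less than $N$. The residual of $u_N$ has $v\ge N$, and $v(u_{N'}-u_N)\ge N$ for $N'>N$.

At each $\theta\in J_k$, apply Lemma 7 to $u_N$ with $N\cos k\theta>c_0$. Modulo $\mathcal E^{k+1}$, the resulting solution is independent of $N$. These solutions form a section $y$ over $J_k$ with $v(y-u_N)\ge N$ for all $N$. So $y$ has image $\sigma^+\mathfrak S^t\tilde y_0$, and $h(x,y)$ has image $\sigma^+\mathfrak S^th(x,\tilde y_0)$.

Uniqueness and the morphism property follow from Lemma 10. Finally $v(y-\sigma^+\tilde y_0)>0$, so $y$ reduces to $\sigma_k\tilde y_0$. ∎

### 2.7. The summation operators

*Proof of Theorem 1.* Fix $t$ and use it at every stage of the induction. Consider an unramified system, and let $k\ge\max\deg q_j$. By (F1), two solutions that agree modulo $\mathcal E^{k+1}$ are equal. So $\sigma_{k+1}\tilde y_0$ is represented on all of $J_k$ by a single solution $y$, which does not change as $k$ increases. We define

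$$\mathcal S_t\,h(x,\tilde y_0)=h(x,y).$$

This germ at $0$ represents $\sigma_lh(x,\tilde y_0)$ for every $l$.

By (2.10) and (F1), a germ of the form $h(x,y)$ that lies in every $\mathcal E^l$ is zero. Hence $\mathcal S_t$ is well defined on $\mathcal D_1$ and inherits the identities satisfied by all the $\sigma_l$. This proves i) on $\mathcal D_1$.

*Lateral sums and reality.* For $t=0$ we have $\sigma_{k+1}=\sigma^+$ on $J_k$ at every stage, and for $t=1$ we have $\sigma_{k+1}=\sigma^-$. The successive lifts are then exactly the data that define, in [MR], the multisum in a direction slightly to one side of $\mathbb R^+$.

Write $f^*(x)=\overline{f(\bar x)}$. By (F3), $\sigma_1$ commutes with $*$. Suppose that $\sigma_k$ does. Uniqueness in Proposition 9 gives $*\,\sigma^+=\sigma^-*$, so that $*\,\mathfrak S=\mathfrak S^{-1}*$. Therefore

$$*\,\sigma^+\mathfrak S^{1/2}=\sigma^-\mathfrak S^{-1/2}*=\sigma^+\mathfrak S^{1/2}*.$$

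For $t=1/2$, Lemma 10 shows that $\sigma_{k+1}$ commutes with $*$. This proves iii) on $\mathcal D_1$.

*Composition with a convergent series.* Let $\phi=\alpha x^m(1+O(1/x))$ be a convergent Laurent series, with $\alpha>0$ and $m\ge1$. The change of variable $\phi$ takes unramified systems to unramified systems, so $\mathcal D_1\circ\phi\subset\mathcal D_1$. We claim that

$$\sigma_l(\tilde f\circ\phi)=(\sigma_k\tilde f)\circ\phi\pmod{\mathcal E^l}\quad\text{on }J_{l-1},\qquad m(k-1)<l\le mk. \tag{2.12}$$

For $l=1$ this follows from (F3). Assume it for some $l$ and all $\tilde f$.

Suppose first that $l<mk$. Then $(\sigma_k\tilde f)\circ\phi$ is defined modulo $\mathcal E^{l+1}$ on $J_{m(k-1)}$, which contains the closure of $J_l$. So it equals both lifts of $\sigma_l(\tilde f\circ\phi)$. The automorphism $\mathfrak S$ of stage $l$ therefore fixes $\tilde f\circ\phi$, and (2.12) follows for $l+1$.

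Now suppose that $l=mk$. Composition with $\phi$ takes the two lifts of stage $k$ to those of stage $mk$, by their uniqueness. It also maps the algebras $\hat{\mathcal T}$ and $\hat{\mathcal R}$ of stage $k$ continuously to those of stage $mk$, multiplying weights by $\alpha^k$. So it intertwines the two automorphisms $\mathfrak S$, and hence their powers.

The sections $\sigma_{mk+1}(\tilde f\circ\phi)$ and $(\sigma_{k+1}\tilde f)\circ\phi$ are thus of differential type and have the same image in $\hat{\mathcal R}$. They agree by Lemma 10. This proves (2.12), and so

$$\mathcal S_t(\tilde f\circ\phi)=(\mathcal S_t\tilde f)\circ\phi. \tag{2.13}$$

Taking $\phi=x^m$, we see that the definition $\mathcal S_t\tilde f(x)=\mathcal S_t[\tilde f(x^\nu)](x^{1/\nu})$ does not depend on $\nu$. This extends i) and iii) to $\mathcal D$.

*General composition.* If $\tilde f(x^\nu)\in\mathcal D_1$, replace $\tilde f$ by this series and $\tilde g$ by $\tilde g^{1/\nu}$, and then ramify $x$. By i) and (2.13), we may thus assume $\tilde f,\tilde g\in\mathcal D_1$. By (1.4), it suffices to treat $\tilde f=\tilde y_0$.

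For large $d$, the equation

$$\frac{dw}{ds}=x^{-d}F(x+x^{-d}s,w)$$

is analytic in $(x^{-1},s,w)$ at the origin. Its flow gives an analytic germ $\Theta$ such that

$$y(x+x^{-d}s)=\Theta(x^{-1},s,y(x))$$

both for $y=\tilde y_0$ and for $y=\mathcal S_t\tilde y_0$.

Write $\tilde g=\phi+\phi^{-d}\tilde s$, where $\phi$ is a truncation of $\tilde g$ and $\tilde s\in\mathcal D_1$ is $o(1)$. Then

$$\tilde y_0\circ\tilde g=\Theta(1/\phi,\tilde s,\tilde y_0\circ\phi),$$

which has entries in $\mathcal D_1$. Applying (1.4) and (2.13) gives ii). ∎

### 2.8. Correspondence between trans-series and solutions

*Proof of Theorem 2.* A solution of $w'=Aw$, with $A\sim\partial_yF(x,\tilde y_0)$, that is asymptotic to zero in a sector around $\mathbb R^+$ involves only decaying exponents, by (F1). If there are none, the theorem follows at once.

Otherwise, let $\rho$ and $\rho'$ be the least and the greatest value of $\Re\lambda_j$ over the decaying exponents. By (2.1), any such solution $w$ satisfies

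$$w=0\qquad\text{or}\qquad\rho\le v_0(w)\le\rho'. \tag{2.14}$$

Write $y_a=\mathcal S_t\tilde y_a$. By Theorem 1 these functions satisfy (2.4), and $v_0(y_a)\ge\Re(a\cdot\lambda)$.

i) Use the form (2.2). Take $N>\rho'+1$, and put

$$u_N(x;C)=\sum_{\Re(a\cdot\lambda)<N}C^ay_a .$$

By (2.4) and Taylor's formula, the residual of $u_N$ has $v_0\ge N$, uniformly for $C$ in a polydisc. It vanishes for $C=0$.

Lemma 6 gives solutions $u_N+w$, with $v_0(w)>N-1$, which are bounded and holomorphic in $C$ on the polydisc. They are defined on a common domain $\Omega$, whose opening does not depend on the polydisc.

Their Taylor coefficients $z_a$ in $C$ satisfy (2.4), with $z_0=y_0$, and $v_0(z_a-y_a)>\rho'$ for every $a$. By induction on $|a|$, the difference $z_a-y_a$ solves the homogeneous linear equation, so it vanishes by (2.14).

Thus (1.5) is the Taylor series of $u_N+w$, and it converges uniformly on smaller polydiscs. Since $N$ was arbitrary, we also obtain $v_0(y^t(\cdot\,;C)-u_N(\cdot\,;C))\ge N$ for every $N$.

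ii) Put $\Phi=(\mathcal S_t\tilde H)x^{-B}e^{-Q}$. If $b$ is supported on indices with $\Re\lambda_j\ge c$, the last estimate gives

$$v_0\big(y^t(\cdot\,;C+b)-y^t(\cdot\,;C)-\Phi b\big)\ge c+\rho. \tag{2.15}$$

For $b\neq0$, take $c=v_0(\Phi b)$. Then (2.15) shows that different constants give different solutions.

Let $y$ be a solution asymptotic to $\tilde y_0$. By (2.14), $v_0(y-y^t(\cdot\,;0))\ge\rho$. Suppose that $w=y-y^t(\cdot\,;C)$ has $v_0(w)\ge c\ge\rho$.

By Lemma 8 and (2.1), there is a unique vector $b$, supported on the decaying exponents with $c\le\Re\lambda_j\le c+\rho/2$, such that $v_0(w-\Phi b)>c+\rho/2$. By (2.15), replacing $C$ by $C+b$ raises the bound $c$ by $\rho/2$. After finitely many steps $c>\rho'$, and then $w=0$ by (2.14).

iii) Parts i) and ii) show that $\Psi_t$ is a bijection. To compute it, run the procedure above with $\mathcal S_0$ and $y=y^t(\cdot\,;C)$. The number of steps does not depend on $C$.

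At each step, $b$ is a linear function of the class of $w$ modulo germs with $v_0>c+\rho/2$. By induction, this class is a polynomial in $C$. So $\Psi_t$ is polynomial. Exchanging the two summations shows that its inverse is polynomial too.

Now assume $q_j=\lambda_jx^k$ for all $j$. Let $\mathcal D'\subset\mathcal D_1$ be the subfield coming from systems all of whose exponents are multiples of $x^k$. It contains the power series in $\tilde H$ and in the $\tilde y_a$.

By (2.11), the automorphisms of the stages $l<k$ fix $\mathcal D'$. So the maps $\sigma_k$ and $\sigma^\pm$ of stage $k$, restricted to $\mathcal D'$, do not depend on $t$. Neither does $\mathfrak S$. Again by (2.11), $\mathfrak S^t$ takes $\mathcal D'$ to series with coefficients in $\mathcal D'$ and exponentials $e^{-\omega x^k}$, $\omega\ge0$.

Apply $\mathfrak S^t$ term by term to $\tilde y(C)$, fixing all the monomials. By Proposition 12, summing with $\mathcal S_0$ the terms of $\mathfrak S^t\tilde y(C)$ with $v_0<N$ reproduces $y^t(\cdot\,;C)$ up to an error with $v_0\ge N$. The same is true of $\tilde y(\Psi_t(C))$. By Lemma 5,

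$$\mathfrak S^t\tilde y(C)=\tilde y(\Psi_t(C)).$$

The group law follows. By (2.5),

$$\Psi_t(C)-C=\sum_aC^a\cdot\Big(\text{constant term of }\tilde\Phi^{-1}(\mathfrak S^t\tilde y_a-\tilde y_a)\Big).$$

In the $j$-th row, the exponentials are $e^{(\lambda_j-a\cdot\lambda-\omega)x^k}$ with $\omega>0$, and their coefficients are polynomials in $t$. A constant term requires $\lambda_j-a\cdot\lambda=\omega$. This is (1.6). ∎

**Remark 13.** Suppose that no exponent has degree greater than $k$, as is the case when the leading matrix is invertible. By §2.7, all the $\mathcal S_t\tilde y_a$ are then analytic and have their asymptotic expansions in every direction of $J_k$. The proof of i), with $N>\max|\lambda_j|+1$, applies in each direction of $J_k$ in which the exponentials with $C_j\ne0$ decay. In rank one with a single exponential $e^{-x}$, this covers all directions of the right half-plane.

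### 2.9. O-minimality

We use the following result of Rolin, Sanz and Schäfke [RSS, Theorem 2.2].

Let $H:(0,\varepsilon]\to\mathbb R^n$ solve a real analytic system $\xi^{p+1}H'=A(\xi,H)$, with $p\ge1$ and $A(0,0)=0$. Assume that $H$ tends to $0$ and has an asymptotic series $\hat H$. Let $T_m$ subtract the Taylor polynomial of degree $m$ and divide by $\xi^m$. Suppose that

$$f\big(\xi,\{(T_m\hat H_j)(P_l(\xi))\}_{j,l}\big)=0\quad\Longrightarrow\quad f\big(\xi,\{(T_mH_j)(P_l(\xi))\}_{j,l}\big)=0$$

for every $m$, every real analytic germ $f$, and all real polynomials $P_l$ that vanish at $0$ and have a positive lowest coefficient. Then the expansion of $\mathbb R_{\rm an}$ by $H$ is o-minimal.

*Proof of Corollary 4.* The definition of a set involves only finitely many of the added functions, and their systems can be juxtaposed. Changing the end point of a half-line only adds a restricted analytic function. So it suffices to treat one real system.

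Put $H(\xi)=(\mathcal S_{1/2}\tilde y_0)(1/\xi)$. By Theorem 1, this is a real solution of an equation of the required form. The implication above follows from (1.4), together with (2.13) for $\phi(x)=1/P_l(1/x)$. ∎

## A. Appendix

### A.1. A trans-series whose balanced sum diverges

*Proof of Proposition 3.* The exponents of (1.7) are $\lambda x$ and $x^2$, and both are decaying. Let $\tilde u\in\mathcal D_1$ be the formal solution of $u'+2xu=1$. For $m\ge2$, the coefficient of $C_1^m$ in the second component of (1.3) is

$$e^{-m\lambda x}\,\tilde u(x-m\lambda/2).$$

Since $\tilde u$ is real, Theorem 1 gives

$$u(x):=\mathcal S_{1/2}\tilde u(x)=e^{-x^2}\Big(\gamma+\int_0^xe^{s^2}ds\Big),\qquad\gamma\in\mathbb R.$$

By (2.13), the sum of the coefficient above is the entire function $e^{-m\lambda x}u(x-m\lambda/2)$.

Fix $x$ and let $m\to\infty$. The argument of $\zeta=x-m\lambda/2$ tends to a point of $(-3\pi/4,-\pi/2)$. Hence

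$$\gamma+\int_0^\zeta e^{s^2}ds\longrightarrow\gamma-\frac{i\sqrt\pi}2\neq0 .$$

The $m$-th term of (1.5) therefore has modulus $\exp\big(-m^2\Re(\lambda^2)/4+O(m)\big)$. Since $\Re(\lambda^2)<0$, it tends to infinity. ∎

The same proof applies to any summation that preserves reality, respects linear differential equations, and commutes with complex translations of $x$.

### A.2. Solutions asymptotic along the real axis only

**Remark 14.** In Theorem 2, suppose also that every exponent with $\Re q_j\to+\infty$ along $\mathbb R^+$ is decaying. This holds whenever $q_j=\lambda_jx^k$ for all $j$. Then in ii) it is enough to assume $y\sim\tilde y_0$ along $\mathbb R^+$.

*Proof.* In the form (2.2), the difference $w=y-\mathcal S_t\tilde y_0$ decays faster than every power of $x$ and satisfies $w'=(-Q'+O(1/x))w$.

Let $U$ be the squared norm of the components with decaying exponents, and $V$ that of the others. For the latter, $\Re q_j'\le0$ for large real $x$. Hence, for some $c,K>0$,

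$$U'\le-cx^{k-1}U+K(U+V)/x,\qquad V'\ge-K(U+V)/x .$$

If $V>U$ at one large $x$, this inequality persists, and then $V\ge\text{const}\cdot x^{-2K}$ with a positive constant. That is impossible. So $V\le U$, and $w=O(e^{-c'x^k})$ for some $c'>0$.

Now replace $v_0$ by the rate of decay along $\mathbb R^+$, and decrease $\rho$ if necessary. Lemma 6 holds with paths lying in $\mathbb R^+$, because the weight can be chosen so that the real parts of the polynomials $P$ are nonconstant. The non-decaying exponents have rate at most $0$. So Lemma 8 and the procedure of §2.8 apply unchanged.

They produce $C$ such that $w=y-y^t(\cdot\,;C)$ has infinite rate. Since $|w|'\ge-K'x^{k-1}|w|$ for some $K'$, it follows that $w=0$. ∎
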